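# Spectral Graph Partitioning with and without Randomness

Claude

*Autonomous unpublished manuscript*

## Balanced Cuts and Induced Expanders at the Cheeger Bound

**Abstract.** Given a graph with $m$ edges and a number $\gamma$, we find a cut of conductance $O(\sqrt\gamma)$ that either is $1/3$-balanced or has a larger side inducing a subgraph of spectral gap at least $\gamma$. The algorithm runs in randomized time $\tilde O(m)$. For every fixed $\delta>0$ it also runs in *deterministic* time $O(m^{1+\delta})$, with the hidden constant in the conductance depending only on $\delta$.

This strengthens the partitioning theorems of Orecchia and Vishnoi and of Orecchia, Sachdeva and Vishnoi, which are randomized and do not produce an induced expander. Flow-based algorithms do produce one, but lose a power of $\log n$ in this guarantee. The derandomization rests on two results of independent interest, both in deterministic time $O(m^{1+\delta})$: spectral sparsification with error $o(1)$, and a constant-factor approximation of the spectral gap.

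# 1 Introduction

## 1.1 Graph Partitioning

Let $G=(V,E)$ be an undirected graph with $n$ vertices and $m$ edges. We allow loops and polynomially bounded positive integer weights $w$, and assume that no vertex is isolated. Write $d_a$ for the weighted degree of $a$, and $\mathrm{vol}(S)=\sum_{a\in S}d_a$. The conductance $\phi(S)$ is the weight of the edges leaving $S$ divided by $\min\{\mathrm{vol}(S),\mathrm{vol}(\bar S)\}$. The cut is *$b$-balanced* if this minimum is at least $b\cdot\mathrm{vol}(V)$.

Recursive algorithms need a partitioning routine that returns an unbalanced cut only when the rest of the graph is well connected. Spielman and Teng [ST04] gave the first nearly-linear-time routine of this kind. Orecchia and Vishnoi removed the logarithmic factors from its conductance.

**Theorem 1.1** [OV11]. *For constant $b$, a randomized algorithm running in time $\tilde O(m/\gamma)$ finds a set $S$ that is empty or has conductance $O_b(\sqrt\gamma)$. With high probability, either $S$ is $\Omega_b(1)$-balanced, or it contains half the volume of every set $T$ with $\mathrm{vol}(T)\le\mathrm{vol}(V)/2$ and $\phi(T)\le c\gamma$. Here $c>0$ is a constant.*

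Orecchia, Sachdeva and Vishnoi [OSV12] later solved the corresponding Balanced Separator problem in randomized time $\tilde O(m)$. Neither result says that the graph left after deleting $S$ is an expander.

Flow-based methods [SW19, ADK23, HMR26] do say this. They return a cut of conductance $q\phi$ that is fairly balanced or leaves an induced subgraph of conductance $\phi$. The best known factors are $q=O(\log n)$ in nearly-linear time and $q=O(\sqrt{\log n/\delta})$ in time $\tilde O(m+n^{1+\delta})$; see Henzinger, Münk and Räcke [HMR26]. To certify a spectral gap $\gamma$ through Cheeger's inequality, these methods must take $\phi\approx\sqrt\gamma$, and so they lose the factor $q$.

All of these algorithms are randomized. The known deterministic algorithms for balanced cuts have approximation factor $(\log m)^{O(1/\delta^2)}$ in time $O(m^{1+\delta})$ [CGL+20], and $(\log n)^{8+o(1)}$ in time $m^{1+o(1)}$ [Chu23]. For very small $\gamma$ these factors give cuts of conductance below $\sqrt\gamma$. For constant $\gamma$ they give nothing.

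## 1.2 Our Contribution

For $U\subseteq V$, let $\mathrm{gap}(U)$ be the largest $\lambda\le\infty$ such that
$$\sum_{\{a,b\}\subseteq U}w_{ab}(x_a-x_b)^2\ \ge\ \lambda\,\min_{c\in\mathbb R}\sum_{a\in U}d_a(x_a-c)^2\qquad\text{for all }x .$$
This is the spectral gap of the graph $G\{U\}$, obtained from $G[U]$ by adding loops that restore the original degrees. It is at most the spectral gap of $G[U]$.

**Theorem 1.2 (Main Theorem).** *Given $G$ and $\gamma\in(0,1)$, the algorithm* GapCut *outputs a set $S$ that is empty or has $\phi(S)\le C\sqrt\gamma$, such that either*

1. *$S$ is $1/3$-balanced, or*
2. *$\mathrm{vol}(S)<\mathrm{vol}(V)/3$ and $\mathrm{gap}(V\setminus S)\ge\gamma$.*

*It has two implementations:*

- *a randomized one, correct with high probability, with running time $\tilde O(m)$ and an absolute constant $C$;*
- *for every fixed $\delta>0$, a deterministic one with running time $O(m^{1+\delta})$ and $C=2^{O(1/\delta^2)}$.*

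The order $\sqrt\gamma$ is optimal regardless of running time. On the $n$-cycle with $\gamma=40/n^2$, the output cannot be empty, and every cut has conductance at least $2/n$.

The theorem implies the guarantee of Theorem 1.1, with overlap tending to $1$ and with no balance parameter.

**Corollary 1.3.** *In case 2, every $T$ with $\mathrm{vol}(T)\le\mathrm{vol}(V)/2$ satisfies*
$$\mathrm{vol}(S\cap T)\ge(1-4\phi(T)/\gamma)\,\mathrm{vol}(T).$$
*Hence, for every $b\in(0,1/2]$, if $G$ has a $b$-balanced cut of conductance at most $\gamma/8$, then $S$ is $b/2$-balanced.*

The deterministic implementation also gives the following.

**Theorem 1.4.** *For every fixed $\delta>0$, deterministic algorithms running in time $O(m^{1+\delta})$ compute, for a simple weighted graph,*

1. *a $(1\pm n^{-c})$-spectral sparsifier with $O(n^{1+\delta})$ edges, where $c=2^{-O(1/\delta)}$;*
2. *a $2^{O(1/\delta^2)}$-approximation of $\mathrm{gap}(V)$.*

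The closest result to part 1 is that of Li and Vaughn [LV26]. Their deterministic $(1\pm\varepsilon)$-sparsifiers are smaller, with $\tilde O(n/\varepsilon^2)$ edges, but take time $m^{1+o(1)}+\tilde O_\varepsilon(n^2)$. We know of no earlier deterministic algorithm that achieves part 2, or conductance $O(\sqrt\gamma)$ for all $\gamma$, in subquadratic time on sparse graphs.

One would like a single algorithm that is deterministic, runs in time $\tilde O(m)$, and has an absolute constant $C$. We do not achieve this, and it remains open. We have not tried to optimize constants.

## 1.3 Graph Decomposition

**Corollary 1.5.** *Within the time bounds of Theorem 1.2, one can partition $V$ into sets $V_i$ with $\mathrm{gap}(V_i)\ge\gamma$, cutting an $O(C\sqrt\gamma\log m)$ fraction of the edge weight.*

This matches the polynomial-time recursive spectral algorithm of Kannan, Vempala and Vetta [KVV04]. Through Cheeger's inequality, the earlier fast decompositions cut a fraction $O(\sqrt\gamma\log^2n)$ in nearly-linear time [ADK23, Vau26], or $O(\sqrt\gamma\log^{3/2}n)$ in time $\tilde O(m+n^{1+\delta})$ [HMR26]. Our improvement concerns the spectral gap of the parts. If only their conductance matters, those bounds are at least as good.

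## 1.4 Overview of Techniques

**The oracle.** We first look for a small set $B$ that carries most of the mass of every slowly mixing function. If the search fails, it yields a sparse cut of substantial volume, which we remove before trying again. With randomness, we find $B$ by a variant of the trace-potential argument of [OV11, OSV12]. A similar marking of large coordinates appears in [Vau26].

**The sieve.** The power method needs a random starting vector, and we replace it by a sieve. Name the vertices by strings of $r$ digits. A long random walk, conditioned to end at a vertex with the same first digit as its start, still detects every slowly mixing function. After $r$ such steps the walk matrix is diagonal, and $B$ can be read from it. Recursing on a few equal parts follows [CGL+20]. Using walks in place of flows is what avoids the logarithmic loss.

**Sparsification.** The sieve needs accurate deterministic sparsifiers. As in [BL06, CGP+18], it suffices to sign the edges so that the signed Laplacian is small. A second sieve bounds its norm by explicit sums over short closed walks, and conditional expectations make those sums small. Both sieves borrow the idea of cancelling one digit at a time from the parity-learning algorithm of Blum, Kalai and Wasserman [BKW03].

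**Trimming.** Deleting $B$ may create new sparse cuts. Flow-based algorithms repair them by trimming [SW19]; the version in [HMR26] also keeps the trimmed cut sparse. We give a spectral counterpart that loses only a constant factor. It solves a nonlinear diffusion equation and deletes a level set of the solution. The analysis uses three classical tools: Picone's inequality, localization by a cutoff function, and Maz'ya's dyadic truncation.

## 1.5 Rest of the Paper

Section 2 states the algorithm and reduces Theorem 1.2 to theorems about two subroutines, Oracle and Trim. These are proved in Sections 3 and 4. The appendix contains the corollaries, the rounding, and the sparsification.

# 2 Algorithm Statement and Main Theorems

## 2.1 Notation

**Size parameters.** A connected graph has gap at least $\mathrm{vol}(V)^{-2}$. For smaller $\gamma$, Theorem 1.2 only asks for connected components. We may therefore fix $N=m^{O(1)}$ with $N\ge2\,\mathrm{vol}(V)^2$ and $N\ge1/\gamma$. We keep the same $N$ on subgraphs, and $\tilde O$ hides powers of $\log N$.

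The deterministic algorithm has a fixed integer parameter $r\ge2$. We assume that $N$ is large in terms of $r$, enlarging it if necessary. Exponents written $O(1/r)$ have absolute constants.

**Functions on the graph.** Divide all weights by $\mathrm{vol}(V)$, and put $\mu_a=d_a/\mathrm{vol}(V)\ge1/N$. Inner products and the norms $\|\cdot\|=\|\cdot\|_2$ and $\|\cdot\|_1$ refer to the probability measure $\mu$. We write $\bar x=\langle x,\mathbf 1\rangle$, $Jx=\bar x\mathbf 1$ and $\|x\|_A=\|x\mathbf 1_A\|$. Multiplication by $\mathbf 1_A$ is $I_A$, and $\mathrm{clip}$ is truncation to $[0,1]$.

**Graph operators.** Let
$$(\mathcal Lx)_a=\frac1{\mu_a}\sum_bw_{ab}(x_a-x_b),\qquad \mathcal E_U(x)=\sum_{\{a,b\}\subseteq U}w_{ab}(x_a-x_b)^2 .$$
Put $\mathcal E(x)=\mathcal E_V(x)=\langle x,\mathcal Lx\rangle$ and $\partial(S)=\mathcal E(\mathbf 1_S)$. The operators $W=I-\mathcal L/2$ and $P_\lambda=\lambda(\mathcal L+\lambda)^{-1}$ are self-adjoint, positive semidefinite and stochastic. Let $\Pi_\kappa$ be the projection onto the span of the eigenvectors of $\mathcal L$ that are orthogonal to $\mathbf 1$ and have eigenvalue at most $\kappa$.

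**Basic facts.**

**Fact 2.1.** *For $f\ge0$, $\int_0^\infty\partial(\{f^2>t\})\,dt\le\sqrt{2\mathcal E(f)}\,\|f\|$.*

The integral equals $\sum w_{ab}|f_a^2-f_b^2|$, so this is the Cauchy–Schwarz inequality.

**Fact 2.2 (Picone).** *If $h>0$ on $U$, then $\mathcal E_U(x)\ge\sum_{a\in U}\frac{x_a^2}{h_a}\sum_{b\in U}w_{ab}(h_a-h_b)$.*

This is the sum over edges of $(x_a-x_b)^2\ge(h_a-h_b)(x_a^2/h_a-x_b^2/h_b)$.

**Approximate computation.** Arithmetic operations have unit cost. A *solve* is the solution of a linear system in $\mathcal L+\lambda$, with $\lambda\ge N^{-2}$, or in a principal submatrix of it. After multiplication by $\mu$, such a system is symmetric and diagonally dominant. For any constant $c$, it can be solved to error $N^{-c}$ in randomized time $\tilde O(m)$ [ST14] and in deterministic time $mN^{o(1)}$ [CGL+20].

Every vector obtained from solves below results from $O(\log N)$ of them, interleaved with $O(1)$-Lipschitz maps. Its error can therefore also be kept below $N^{-c}$. We write the proofs for exact vectors and leave constant-factor slack in the tests. Section 4 treats the two places where a pointwise inequality matters.

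## 2.2 Covers and Witnesses

Fix $\beta=10^{-18}$ and a scale $\Lambda\in[1/N,1]$.

**Definition 2.3.** A *cover* is a set $B$ with $\mu(B)\le\beta$ such that $\|\Pi_\Lambda x\|\le\|x\|/4$ for every $x$ vanishing on $B$. A *$(\kappa,\nu)$-witness* is a vector $x$ with $\|x\|_\infty\le1$ and $\|\Pi_\kappa x\|\ge\nu$.

Taking adjoints, a cover satisfies $\|\Pi_\Lambda y\|_{\bar B}\le\|y\|/4$ for every $y$. Split $y$ into its mean, $\Pi_\Lambda y$, and the remainder. This gives
$$\|y\|_{\bar B}\le|\bar y|+\tfrac14\|y\|+\sqrt{\mathcal E(y)/\Lambda}. \tag{2.1}$$

A witness can be rounded to a large sparse cut. The proof is in Appendix A.2.

**Lemma 2.4 (Rounding).** *From a $(\kappa,\nu)$-witness with $\kappa,\nu\ge1/N$, we can find a set $S$ with $\Omega(\nu^4)\le\mu(S)\le1/2$ and $\partial(S)=O(\sqrt\kappa)\mu(S)$. This takes $O(\log N)$ solves and a sweep.*

## 2.3 The Algorithm

**Theorem 2.5 (Main Theorem on Oracle).** Oracle$(G,\Lambda)$ *returns a cover or a $(K\Lambda,\nu)$-witness. It can be implemented*

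1. *deterministically, in time $mN^{O(1/r)}$, with $K=2^{O(r^2)}$ and $\nu=N^{-1/r}$;*
2. *with high probability, in time $\tilde O(m)$, with $K=512$ and $\nu=\Omega(1/\log N)$.*

**Theorem 2.6 (Trimming).** *Given a cover,* Trim *returns a set $S$ with*
$$\mu(S)\le1/3,\qquad\partial(S)=O(\sqrt\Lambda)\,\mu(S),\qquad\mathrm{gap}(V\setminus S)\ge\Lambda/(2\cdot10^7).$$
*It uses $O(\log N)$ solves and $\tilde O(m)$ further deterministic time.*

> **The GapCut algorithm.** Set $\Lambda=2\cdot10^7\gamma$ and $S=\emptyset$. While $\mu(S)<1/3$:
> 1. Run Oracle on $G\{V\setminus S\}$.
> 2. If it returns a witness, round it by Lemma 2.4 and add the resulting set to $S$.
> 3. If it returns a cover, run Trim on $G\{V\setminus S\}$, add the resulting set to $S$, and leave the loop.
>
> Output $S$.

**Proof of Theorem 1.2.** If $\Lambda>1$, the conductance bound is trivial. If one vertex has measure above $2/3$, we output all the other vertices. Otherwise a greedy choice gives a $1/3$-balanced set.

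Now let $\Lambda\le1$. Each added set has at most half the remaining volume, so the output has $\mu(S)\le2/3$. In the graph where it was found, each added set has boundary at most $O(\sqrt{K\gamma})$ times its volume. Every edge leaving $S$ belongs to one of these boundaries. Thus $\partial(S)=O(\sqrt{K\gamma})\mu(S)$, and $\phi(S)=O(\sqrt{K\gamma})$ unless $S$ is empty.

If $\mu(S)\ge1/3$, we are in case 1. Otherwise the last step was Trim, and Theorem 2.6 gives case 2. Each execution of step 2 removes measure $\Omega(\nu^4)$, so there are $O(\nu^{-4})$ iterations. The total time is $\tilde O(m)$ or $mN^{O(1/r)}$, respectively. Take $r=\Theta(1/\delta)$. ∎

# 3 Proof of Main Theorem on Oracle

## 3.1 Preliminaries

Call a linear map between weighted spaces $L^2(\pi')\to L^2(\pi)$ *tame* if it increases neither the $L^1$ norm nor the $L^\infty$ norm. A tame map has $L^2$ operator norm at most $1$. Products, adjoints and averages of tame maps are tame. So is the entrywise absolute value $|F|$ of a tame map $F$, and so is any map obtained from $F$ by deleting entries.

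Put $\varepsilon_r=N^{-8^{-r}}$. The following lemma is proved in Appendix A.4.

**Lemma 3.1 (Sparse Arithmetic).** *The following can be computed deterministically.*

1. *Let $F,F'$ be composable tame maps with $z$ nonzero entries in all, between spaces of at most $n$ points with masses in $[N^{-2},2]$. In time $(n+z)N^{O(1/r)}$, we can compute a tame map within $O(\varepsilon_r)$ of $FF'$ in operator norm that has $nN^{O(1/r)}$ nonzero entries.*
2. *Let $t\le N^2$ be a power of two. In time $mN^{O(1/r)}$, we can compute a self-adjoint tame map within $O(\varepsilon_r\log N)$ of $W^t$.*

The size of the output in part 1 does not depend on $z$. Repeated use therefore does not increase the exponent.

## 3.2 The Deterministic Oracle

Set
$$k=\lceil N^{1/r}\rceil,\qquad \ell=10\cdot16^r,\qquad\rho=k^{-1/\ell},\qquad\eta=\rho^{5\cdot2^r},\qquad\zeta=\frac1{r\ell(2\ell)^r}.$$
Since $\eta=k^{-8^{-r}/2}$, we have $\eta\ge\sqrt{\varepsilon_r}\ge N^{-1/r}$ and $\eta\ge k^{-1/2}$. Also $1/\zeta=2^{O(r^2)}$. Name the vertices by distinct strings in $[k]^r$.

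We construct self-adjoint tame maps $M_0,\dots,M_r$ on $L^2(\mu)$. The map $M_j$ has nonzero entries only between vertices that agree in their first $j$ digits. In particular, $M_r$ is diagonal.

**The first matrix.** Let $t$ be the power of two with
$$\frac{\zeta\ln N}{4\Lambda}<t\le\frac{\zeta\ln N}{2\Lambda}.$$
The map $J$ is a product of two tame maps through a one-point space. Lemma 3.1, followed by symmetrization, gives $M_0$ with
$$\|M_0-\tfrac12(W^t-J)\|\le\eta. \tag{3.1}$$

**One level of the sieve.** Let $M=M_j$. For $i\in[k]$, let $A_i$ be the set of vertices whose digit $j+1$ is $i$. For $0\le u\le\ell$, define the positive function
$$q_{i,u}=|M|^u\mathbf 1_{A_i}+1/k,$$
which we also use as a multiplication operator. We have $\sum_iq_{i,u}\le2$ and $|M|q_{i,u}\le q_{i,u+1}$.

Consequently the maps
$$q_{i,0}^{-1}I_{A_i}:L^2(\mu)\to L^2(q_{i,0}\mu),\qquad q_{i,u+1}^{-1}Mq_{i,u}:L^2(q_{i,u}\mu)\to L^2(q_{i,u+1}\mu)$$
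are tame. Their composition is $F_i=q_{i,\ell}^{-1}M^\ell I_{A_i}$. Define
$$H=\sum_iF_i^*F_i=\sum_iI_{A_i}M^\ell q_{i,\ell}^{-1}M^\ell I_{A_i}.$$
This map is block diagonal with respect to the first $j+1$ digits.

Approximate each $F_i^*F_i$ by $2\ell+1$ applications of Lemma 3.1(1). Symmetrize the result, and delete its entries outside the blocks contained in $A_i$. Neither operation increases the error. The $k$ approximations occupy disjoint blocks, so their sum $M_{j+1}$ is tame and
$$\|M_{j+1}-H\|=O(\ell\varepsilon_r)\le\eta .$$
Building all the matrices takes time $mN^{O(1/r)}$.

The next lemma says that a level loses no vector of large quadratic form.

**Lemma 3.2.** *If $\|x\|=1$, then $\langle x,M_jx\rangle^{2\ell}\le2(\langle x,M_{j+1}x\rangle+\eta)$.*

*Proof.* By Cauchy–Schwarz, at each vertex,
$$(M^\ell x)^2=\Big(\sum_iM^\ell I_{A_i}x\Big)^2\le2\sum_i\frac{(M^\ell I_{A_i}x)^2}{q_{i,\ell}}.$$
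Averaging over $\mu$ gives $\|M^\ell x\|^2\le2\langle x,Hx\rangle$. Jensen's inequality gives $\langle x,Mx\rangle^{2\ell}\le\|M^\ell x\|^2$. ∎

In the other direction, a bounded vector can be carried back through a level. The loss is a power of $\rho$, not of $1/k$, which is the reason for using long walks.

**Lemma 3.3.** *Suppose $\|y\|_\infty\le1$ and $\|M_{j+1}y\|_1\ge\alpha\ge4\eta$. In time $mN^{O(1/r)}$ we can find $y'$ with $\|y'\|_\infty\le1$ and $\|M_jy'\|_1\ge\rho^3\alpha^2$.*

*Proof.* Since each $F_i^*$ is tame,
$$\alpha-\eta\le\|Hy\|_1\le\sum_i\|M^\ell I_{A_i}y\|_1. \tag{3.2}$$
Let $Z_0$ be the $n\times k$ matrix with columns $I_{A_i}y$. Write $|\cdot|_1$ and $|\cdot|_2$ for the unweighted norms of a row. For $u<\ell$, obtain $Z_{u+1}$ from $MZ_u$ by zeroing every row with $|\cdot|_2>\rho^{u+1}$.

As $M$ is tame, all rows of $Z_u$ and $MZ_u$ have $|\cdot|_1\le1$. The rows of $Z_\ell$ have $|\cdot|_1\le\sqrt k\rho^\ell=k^{-1/2}\le\eta$. Moreover,
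$$M^\ell Z_0=Z_\ell+\sum_{u<\ell}M^{\ell-1-u}(MZ_u-Z_{u+1}).$$
So the right side of (3.2) is at most $\eta$ plus the total measure of the rows zeroed in all steps. Some step $u$ therefore zeroes rows of measure at least $\alpha/(2\ell)$.

Put $Z=Z_u/\rho^u$ and $\theta=\rho\alpha/(2\ell)$. Every row of $Z$ has $|\cdot|_2\le1$, and $\sum_a\mu_a|(MZ)_a|_2\ge\theta$.

We round $Z$ as in Alon and Naor [AN06]. Let $\xi$ range over a 4-wise independent family of $O(k^2)$ vectors in $\{\pm1\}^k$ [ABI86], and put $z=Z\xi$. The fourth moment bound gives $\mathbb E|\xi\cdot v|\ge|v|_2/2$ for every $v\in\mathbb R^k$. Hence $\mathbb E\|Mz\|_1\ge\theta/2$.

Let $z'$ be $z$ truncated to $[-1/\theta,1/\theta]$. Pointwise $|z-z'|\le\theta z^2/4$, so $\mathbb E\|z-z'\|_1\le\theta/4$. Thus $\mathbb E\|Mz'\|_1\ge\theta/4$. Try every $\xi$, and return $y'=\theta z'$ for the best one. Then $\|My'\|_1\ge\theta^2/4\ge\rho^3\alpha^2$, because $N$ is large. ∎

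**Proof of Theorem 2.5(1).** Let $B=\{a:M_r(a,a)>\rho\}$.

*Case 1: $\mu(B)\le\beta$.* Let $x$ be a unit vector vanishing on $B$, so that $\langle x,M_rx\rangle\le\rho$. Since $\eta\le\rho$ and $6^{1/(2\ell)}\le2$, Lemma 3.2 and downward induction give
$$\langle x,M_jx\rangle\le2\rho^{(2\ell)^{j-r}}.$$
In particular $\langle x,M_0x\rangle\le2N^{-\zeta}$. By (3.1), $\langle x,(W^t-J)x\rangle\le6N^{-\zeta}$. On the other hand,
$$W^t-J\succeq(1-\Lambda/2)^t\,\Pi_\Lambda\succeq N^{-\zeta/2}\,\Pi_\Lambda .$$
So $\|\Pi_\Lambda x\|^2\le6N^{-\zeta/2}\le1/16$, and we return the cover $B$.

*Case 2: $\mu(B)>\beta$.* Then $\|M_r\mathbf 1\|_1\ge\beta\rho\ge\rho^2$. Put $\alpha_j=\rho^{5\cdot2^{r-j}-3}$. These numbers satisfy $\alpha_r=\rho^2$, $\alpha_j=\rho^3\alpha_{j+1}^2$ and $\alpha_j\ge4\eta$.

Applying Lemma 3.3 $r$ times gives $y$ with $\|y\|_\infty\le1$ and $\|M_0y\|_1\ge4\eta$. By (3.1), $\|(W^t-J)y\|\ge6\eta$. For $\kappa=8\Lambda/\zeta$,
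$$\|(W^t-J)y\|\le\|\Pi_\kappa y\|+e^{-\kappa t/2}\le\|\Pi_\kappa y\|+1/N .$$
So $y$ is a $(\kappa,\eta)$-witness, and we return it. ∎

## 3.3 The Randomized Oracle

Let $p=\lceil10\log_2N\rceil$. Let $T=O(\log^2N)$ be the bound on the number of rounds proved below, and put $\Theta=T/\beta$. Start with $B=\emptyset$ and repeat the following at most $T$ times.

1. Put $M=I_{\bar B}(P_\Lambda-J)I_{\bar B}$. Compute $z=M^pg$ for a standard Gaussian vector $g$ of $L^2(\mu)$.
2. If $\|z\|\le64^{-p}$, return $B$.
3. Let $Y=\{a:z_a^2>\Theta\|z\|^2\}$. If $\|z\|_Y\le\|z\|/512$, return $z\mathbf 1_{\bar Y}/(\sqrt\Theta\,\|z\|)$.
4. Otherwise add $Y$ to $B$.

**Proof of Theorem 2.5(2).** Each $Y$ has measure at most $1/\Theta$, so $\mu(B)\le\beta$ throughout. Note that $0\preceq M\preceq I$.

*Step 2 returns a cover.* With high probability, the component of $g$ along a top eigenvector of $M$ is at least $N^{-9}$ in absolute value. The test then forces $\|M\|\le1/32$. Since $P_\Lambda-J\succeq\frac12\Pi_\Lambda$, the set $B$ is a cover.

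*Step 3 returns a witness.* With high probability $\|g\|\le N$. The power mean inequality then gives
$$\frac{\langle z,Mz\rangle}{\|z\|^2}\ge\Big(\frac{\|z\|}{\|g\|}\Big)^{1/p}\ge\frac1{128}.$$
For $x=z\mathbf 1_{\bar Y}$ we get $\langle x,Mx\rangle\ge\langle z,Mz\rangle-2\|z\|\|z\|_Y\ge\|z\|^2/256$. This $x$ vanishes on $B$, and $P_\Lambda-J\preceq\Pi_{512\Lambda}+I/512$. Hence $\|\Pi_{512\Lambda}x\|^2\ge\|z\|^2/512$. The returned vector is a witness with $\nu=(512\Theta)^{-1/2}$.

*The number of rounds.* Put $\tau_a=(M^{2p})_{aa}$ and $\Psi=\sum_a\tau_a=\mathrm{Tr}\,M^{2p}\le N$. With high probability, $\mu_az_a^2\le O(\log N)\tau_a$ for all $a$. By the Paley–Zygmund inequality, $\|z\|^2\ge\Psi/2$ with probability at least $1/12$. If both events hold and we reach step 4, then $\sum_{a\in Y}\tau_a=\Omega(\Psi/\log N)$.

The next value of $\Psi$ is at most $\sum_{a\notin Y}\tau_a$. To see this, sum $\langle v,Mv\rangle^{2p}\le\langle v,M^{2p}v\rangle$ over an orthonormal eigenbasis of the restriction of $M$ to $\bar Y$.

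So $\Psi$ never increases. With constant probability, a round either stops or multiplies $\Psi$ by $1-\Omega(1/\log N)$. Once $\Psi\le64^{-2p}/N$, step 2 returns with high probability. Hence $O(\log^2N)$ rounds suffice, with a constant independent of $\Theta$. Each round uses $p$ solves. ∎

# 4 Proof of the Theorem on Trim

We first replace the cover by a set $X$ whose indicator has a low-energy extension. We then grow $X$ until its complement is an expander.

## 4.1 Finding a Seed

**Lemma 4.1.** *Given a cover $B$, with $O(\log N)$ solves we can find a set $X$ and a function $u$ with $\mathbf 1_X\le u\le1$ such that*
$$\mathcal E(u)+\Lambda\|u\|^2\le1024\,\Lambda\,\mu(X\cap B), \tag{4.1}$$
$$\|y\|\le4|\bar y|+6\sqrt{\mathcal E(y)/\Lambda}\qquad\text{for every $y$ vanishing on $X$.} \tag{4.2}$$

*Proof.* Define
$$g_0=\mathbf 1_B,\qquad f_j=P_\Lambda g_j,\qquad g_{j+1}=\mathbf 1_B\min\{1,2f_j\}.$$
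The update is monotone and $g_1\le g_0$, so the $g_j$ decrease.

We claim that any $X\supseteq\{f_j>1/2\}$ satisfies (4.2). We have $\mathcal Lf_j=\Lambda(g_j-f_j)\ge-\Lambda f_j$ everywhere. On $B\setminus X$ we have $g_j\ge g_{j+1}=2f_j$, so $\mathcal Lf_j\ge\Lambda f_j$ there.

The function $f_j$ is positive on the connected components that meet $B$. Fact 2.2 on these components shows that, for $y$ vanishing on $X$,
$$\mathcal E(y)\ge\Lambda\|y\|_B^2-\Lambda\|y\|_{\bar B}^2 .$$
Thus $\|y\|\le\|y\|_B+\|y\|_{\bar B}\le2\|y\|_{\bar B}+\sqrt{\mathcal E(y)/\Lambda}$. Substituting (2.1) proves the claim.

Stop at the first $j$ with $\|f_j\|_\infty\le1/4$ or $\|g_j\|\le4\|f_j\|_B$. Until then $\|g_{j+1}\|\le\|g_j\|/2$. Since $\|f_j\|_\infty\le\sqrt N\|g_j\|$, we stop within $O(\log N)$ steps. If $\|f_j\|_\infty\le1/4$, return $X=\emptyset$ and $u=0$.

Otherwise put $f=f_j$. Then $\|f\|_B\ge1/(16\sqrt N)$, and
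$$\mathcal E(f)+\Lambda\|f\|^2=\Lambda\langle f,g_j\rangle\le4\Lambda\|f\|_B^2 .$$
For each $\theta\in\{1/4,1/8,\dots\}$ with $\theta\ge1/N$, put $u_\theta=\mathrm{clip}(2f/\theta-1)$. The functions $\theta u_\theta/2$ are disjoint horizontal slices of $f$. Therefore
$$\sum_\theta\theta^2\big(\mathcal E(u_\theta)+\Lambda\|u_\theta\|^2\big)\le4\big(\mathcal E(f)+\Lambda\|f\|^2\big)\le16\Lambda\|f\|_B^2 .$$

Every value $f_a\ge2/N$ has a level $\theta\in[f_a/4,f_a]$. The smaller values contribute at most half of $\|f\|_B^2$. Therefore
$$\sum_\theta\theta^2\mu(B\cap\{f\ge\theta\})\ge\|f\|_B^2/32 .$$
For some $\theta$, the pair $X=\{f\ge\theta\}$, $u=u_\theta$ thus satisfies (4.1) with $512$ in place of $1024$.

The spare factor of two absorbs numerical error. Since $\theta\le1/4$, the computed set $X$ still contains the exact set $\{f_j>1/2\}$, so the claim applies. ∎

## 4.2 Proof of Theorem 2.6

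If $X=\emptyset$, then (4.2) gives $\mathrm{gap}(V)\ge\Lambda/36$, and we return $S=\emptyset$. Otherwise put
$$\varepsilon=10^{-6},\qquad\lambda=\varepsilon\Lambda,\qquad\omega=\mu(X\cap B)\le\beta .$$

**The diffusion.** Let $v$ minimize $\mathcal E(v)+\lambda\|v\|^2$ subject to $v=1$ on $X$. By (4.1), the minimum is at most $1024\Lambda\omega$. In particular $800\|v\|^2\le\varepsilon$.

For a vector $z$, let $P'z$ be the function $y$ that vanishes on $X$ and solves $(\mathcal L+\lambda)y=\lambda z$ off $X$. By the maximum principle, $0\le P'\le P_\lambda$ entrywise, $v\ge0$, and $v+P'\mathbf 1=\mathbf 1$.

For $y=P'z$ we have $\mathcal E(y)+\lambda\|y\|^2=\lambda\langle y,z\rangle$, whence $\mathcal E(y)\le\lambda\|z\|^2$. Also $|\bar y|\le\|z\|_1\le\sqrt{\mu(\mathrm{supp}\,z)}\,\|z\|$. So (4.2) gives
$$\|P'z\|\le10\sqrt\varepsilon\,\|z\|=\|z\|/100\qquad\text{whenever }\mu(\mathrm{supp}\,z)\le\varepsilon. \tag{4.3}$$

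Put $\psi(t)=\mathrm{clip}(10t-1)$, and consider the map $f\mapsto v+P'\psi(f)$ on the set
$$\{f:\ 0\le f\le1,\ \|f\|\le2\|v\|\}.$$
For $f$ in this set, $\psi(f)$ is supported on measure at most $100\|f\|^2\le\varepsilon/2$. By (4.3), the map is $1/10$-Lipschitz. It sends $0$ to $v$, so it maps the set into itself. Its fixed point $f$ can therefore be approximated with $O(\log N)$ solves.

The fixed point equals $1$ on $X$ and satisfies $\mathcal Lf=\lambda(\psi(f)-f)$ off $X$. Moreover,
$$\|f\|^2\le4\|v\|^2=O(\omega),\qquad\sqrt{\mathcal E(f)}\le\sqrt{\mathcal E(v)}+20\sqrt\lambda\,\|v\|=O(\sqrt{\Lambda\omega}).$$

From now on $f$ denotes the computed approximation, clipped to $[0,1]$ and set to $1$ on $X$. It satisfies these bounds up to a constant factor. With room for the numerical error, it also satisfies
$$\mathcal Lf\ge-\lambda\ \text{ on }\{f<1/4\},\qquad\mathcal Lf\ge\lambda/5\ \text{ on }\{1/4\le f\le3/4\}. \tag{4.4}$$

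**The cut.** By Fact 2.1, some $\theta\in[1/2,3/4]$ gives a set $S=\{f>\theta\}$ with $\partial(S)=O(\sqrt\Lambda\,\omega)$. A sweep finds it. Since $S\supseteq X$, we have $\omega\le\mu(S)$. Also $\mu(S)\le4\|f\|^2<1/3$.

**The gap.** Put $U=V\setminus S$ and $R=\{f<1/4\}\subseteq U$. Define
$$h=1+3f-f^2,\qquad\Gamma_a=\sum_{b\in V}w_{ab}(f_a-f_b)^2 .$$
The function $h$ takes values in $[1,3]$ and increases with $f$. It satisfies
$$h_a-h_b=(3-2f_a)(f_a-f_b)+(f_a-f_b)^2 .$$
The deleted vertices have larger $h$ than the remaining ones. So for $a\in U$,
$$\sum_{b\in U}w_{ab}(h_a-h_b)\ge\sum_{b\in V}w_{ab}(h_a-h_b)=(3-2f_a)\,\mu_a(\mathcal Lf)_a+\Gamma_a .$$
This inequality is why deleting a level set of $f$ creates no new bottleneck.

Let $x$ be any function on $U$, and write $\Sigma=\sum_{a\in U}\Gamma_ax_a^2$. Since $(3-2f)/h\in[1/3,3]$, Fact 2.2 and (4.4) give
$$\mathcal E_U(x)+3\lambda\|x\|_R^2\ \ge\ \tfrac13\Sigma+\tfrac\lambda{15}\|x\|_{U\setminus R}^2. \tag{4.5}$$

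Let $\chi=\mathrm{clip}(2-4f)$, which is $1$ on $R$ and $0$ on $S$. Put $y=\chi x$, extended by zero to $S$. After adding a constant to $x$, we may assume $\bar y=0$.

On an edge inside $U$ we have $y_a-y_b=\chi_b(x_a-x_b)+x_a(\chi_a-\chi_b)$. On an edge from $a\in U$ to $b\in S$, only the second term occurs. Using $|\chi_a-\chi_b|\le4|f_a-f_b|$ and then (4.5),
$$\mathcal E(y)\le2\mathcal E_U(x)+32\Sigma\le98\,\mathcal E_U(x)+288\lambda\|x\|_R^2 .$$
Since $y$ vanishes on $X$, (4.2) gives
$$10^6\lambda\|x\|_R^2\le\Lambda\|y\|^2\le36\,\mathcal E(y)\le3528\,\mathcal E_U(x)+10368\lambda\|x\|_R^2 .$$
Hence $\lambda\|x\|_R^2\le\mathcal E_U(x)/100$. Substituting this into (4.5) yields $\lambda\|x\|_U^2\le16\,\mathcal E_U(x)$. Thus $\mathrm{gap}(U)\ge\lambda/16\ge\Lambda/(2\cdot10^7)$. ∎

# References

- [ABI86] N. Alon, L. Babai, A. Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. J. Algorithms, 1986.
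- [ADK23] D. Agassy, D. Dorfman, H. Kaplan. Expander decomposition with fewer inter-cluster edges using a spectral cut player. arXiv:2205.10301.
- [AN06] N. Alon, A. Naor. Approximating the cut-norm via Grothendieck's inequality. SIAM J. Comput., 2006.
- [BKW03] A. Blum, A. Kalai, H. Wasserman. Noise-tolerant learning, the parity problem, and the statistical query model. J. ACM, 2003.
- [BL06] Y. Bilu, N. Linial. Lifts, discrepancy and nearly optimal spectral gap. Combinatorica, 2006.
- [CCL+15] D. Cheng, Y. Cheng, Y. Liu, R. Peng, S.-H. Teng. Efficient sampling for Gaussian graphical models via spectral sparsification. COLT 2015.
- [CGL+20] J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. arXiv:1910.08025.
- [CGP+18] T. Chu, Y. Gao, R. Peng, S. Sachdeva, S. Sawlani, J. Wang. Graph sparsification, spectral sketches, and faster resistance computation, via short cycle decompositions. FOCS 2018.
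- [Chu23] J. Chuzhoy. A distanced matching game, decremental APSP in expanders, and faster deterministic algorithms for graph cut problems. arXiv:2211.10556.
- [HMR26] M. Henzinger, R. Münk, H. Räcke. Better approximation for sparsest cut oracles with balance guarantees. arXiv:2612.34855.
- [KLP+16] R. Kyng, Y. T. Lee, R. Peng, S. Sachdeva, D. Spielman. Sparsified Cholesky and multigrid solvers for connection Laplacians. arXiv:1512.01892.
- [KMP22] R. Kyng, S. Meierhans, M. Probst Gutenberg. Derandomizing directed random walks in almost-linear time. arXiv:2208.10959.
- [KVV04] R. Kannan, S. Vempala, A. Vetta. On clusterings: good, bad and spectral. J. ACM, 2004.
- [LV26] J. Li, T. Vaughn. Deterministic spectral sparsification in almost-linear time for dense graphs. arXiv:2608.13910.
- [OSV12] L. Orecchia, S. Sachdeva, N. Vishnoi. Approximating the exponential, the Lanczos method and an $\tilde O(m)$-time spectral algorithm for balanced separator. arXiv:1111.1491.
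- [OV11] L. Orecchia, N. Vishnoi. Towards an SDP-based approach to spectral methods. arXiv:1010.4108.
- [PS14] R. Peng, D. Spielman. An efficient parallel solver for SDD linear systems. STOC 2014.
- [RV05] E. Rozenman, S. Vadhan. Derandomized squaring of graphs. RANDOM 2005.
- [ST04] D. Spielman, S.-H. Teng. Nearly-linear time algorithms for graph partitioning, graph sparsification, and solving linear systems. STOC 2004.
- [ST14] D. Spielman, S.-H. Teng. Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. SIAM J. Matrix Anal. Appl., 2014.
- [SW19] T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. arXiv:1812.08958.
- [Vau26] T. Vaughn. Cut-matching with attenuation: faster expander decompositions and approximate max flow. arXiv:2611.36753.

# A Appendix

## A.1 Proofs of the Corollaries and Theorem 1.4

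**Proof of Corollary 1.3.** Put $U=V\setminus S$ and $T'=T\cap U$. Since $\mu(U)>2/3$ and $\mu(T')\le1/2$,
$$\phi(T)\mu(T)\ge\mathcal E_U(\mathbf 1_{T'})\ge\gamma\,\mu(T')\Big(1-\frac{\mu(T')}{\mu(U)}\Big)\ge\frac\gamma4\mu(T').$$
This is the first claim. The second follows from it in case 2, and is immediate in case 1. ∎

**Proof of Corollary 1.5.** Run GapCut on $G\{U\}$, starting from $U=V$. In case 1, recurse on both sides. In case 2, make $U\setminus S$ a part and recurse on $S$ if it is nonempty.

Each recursive call has at most $2/3$ of its parent's volume, so the depth is $O(\log N)$. The calls at one depth are on disjoint vertex sets. Together they have $O(m)$ edges and cut an $O(C\sqrt\gamma)$ fraction of the weight. ∎

**Proof of Theorem 1.4.** Part 1 is Theorem A.2 below, with $r=\Theta(1/\delta)$.

For part 2, we may assume that $G$ is connected and $n\ge2$, so that $1/N\le\mathrm{gap}(V)\le2$. Run the deterministic Oracle at scale $\Lambda$. A witness shows that $\mathrm{gap}(V)\le K\Lambda$.

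If it returns a cover, apply Lemma 4.1. If $X=\emptyset$, then $\mathrm{gap}(V)\ge\Lambda/36$. Otherwise $\bar u\le\|u\|\le1/4$ by (4.1), so $\|u-\bar u\|^2\ge\mu(X)/2$ and $\mathrm{gap}(V)\le2048\Lambda$. Trying all $\Lambda=2^{-i}\ge1/N$ determines the gap within a factor $O(K)$. ∎

## A.2 Proof of Lemma 2.4

Put $u_j=P_\kappa^j(x-\bar x)$, so that $\|u_0\|\le1$ and $\|u_j\|\ge2^{-j}\nu$. Let $j\ge1$ be the first index with $\|u_j\|\ge\|u_{j-1}\|/4$. Then $2^{-(j-1)}\nu\le\|u_{j-1}\|\le4^{-(j-1)}$, so $2^{j-1}\le1/\nu$. Hence $u=u_j$ satisfies
$$\|u\|\ge\nu^2/2,\qquad\mathcal E(u)\le\kappa\langle u,u_{j-1}\rangle\le4\kappa\|u\|^2 .$$
It has mean zero, and its values lie in an interval of length $2$.

Subtract a $\mu$-median from $u$. Let $v$ be the positive or the negative part of the result, whichever has larger norm. Then $0\le v\le2$, $\mu(\mathrm{supp}\,v)\le1/2$, $\|v\|^2\ge\|u\|^2/2$ and $\mathcal E(v)\le8\kappa\|v\|^2$.

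Put $S_t=\{v^2>t\}$. Then $\int_0^4\mu(S_t)\,dt=\|v\|^2$, and Fact 2.1 gives $\int_0^4\partial(S_t)\,dt\le4\sqrt\kappa\|v\|^2$. The levels with $\mu(S_t)<\|v\|^2/8$ contribute at most half of the first integral. So some level has $\mu(S_t)\ge\|v\|^2/8\ge\nu^4/64$ and $\partial(S_t)\le8\sqrt\kappa\,\mu(S_t)$. ∎

## A.3 Deterministic Sparsification

In this subsection norms are Euclidean, and $L$ denotes a combinatorial Laplacian. For edge signs $\sigma\in\{\pm1\}^E$, put
$$L_\sigma=\sum_{\{a,b\}\in E}\sigma_{ab}(e_a-e_b)(e_a-e_b)^{\mathsf T}.$$
Set $k=\lceil N^{2/r}\rceil$, $s=\lceil N^{1/r^2}\rceil$ and $D=2^{r+3}s^2k$. Thus $D=N^{O(1/r)}$.

**Lemma A.1 (Signing).** *Given a simple unweighted graph with at most $N^2$ vertices and maximum degree at most $D$, we can deterministically find signs with $\|L_\sigma\|\le5\varepsilon_r^2D$ in time $|E|\,N^{O(1/r)}$.*

*Proof.* Name the vertices by distinct strings in $[k]^r$. An *arc* $(a,b,Z)$ has a tail $a$, a head $b$, and a nonempty label $Z\subseteq E$. We allow $a=b$. Write $\sigma^Z=\prod_{e\in Z}\sigma_e$.

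For $j=0,\dots,r$, we construct a multiset of arcs, independent of $\sigma$, and let
$$A_j=\sum_{(a,b,Z)}\sigma^Ze_ae_b^{\mathsf T}.$$
Put $D_j=Ds^j$ and $\kappa_j=2(2s)^j$. The arcs of level $j$ will have these properties:

- The multiset is closed under reversal, and each vertex is the tail of at most $D_j$ arcs.
- The two ends of each arc agree in their first $j$ digits.
- Each edge of $E$ occurs in the labels of at most $\kappa_j$ arcs.

At level $0$, each edge $e$ gives two opposite arcs with label $\{e\}$.

*The sieve.* To pass to level $j+1$, group the arcs with tail $a$ by digit $j+1$ of their head. Sort a group of $g$ arcs by label, and deal them cyclically into $\max\{\lceil g/s\rceil,\kappa_j\}$ *bundles*. A label occurs at most $\kappa_j$ times, so each bundle has at most $s$ arcs, with distinct labels. The number of bundles at $a$ is at most $D_j/s+k\kappa_j\le2D_j/s$.

For each ordered pair of different arcs $(a,b,Z)$ and $(a,b',Z')$ in one bundle, create the arc $(b,b',Z\triangle Z')$. Its label is nonempty. Each old arc is the first member of fewer than $s$ pairs and the second member of fewer than $s$ pairs. The three properties follow.

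For a vector $x$ and a bundle $Q$, put $x_Q=\sum_{(a,b,Z)\in Q}\sigma^Zx_b$. Apply Cauchy–Schwarz at each vertex and expand the squares:
$$\|A_jx\|^2\le\frac{2D_j}s\sum_Qx_Q^2\le\frac{2D_j}s\big(D_j\|x\|^2+x^{\mathsf T}A_{j+1}x\big).$$
So, for every choice of signs, the ratios $\rho_j=\|A_j\|/D_j$ satisfy
$$\rho_j^2\le2/s+2\rho_{j+1}. \tag{A.1}$$

*Choosing the signs.* We make every row sum of $A_j$ at most $D_j/s$ in absolute value, for both $j=0$ and $j=r$. Order the edges, and group the terms of a row sum by the last edge of their label. The row sum becomes $\sum_e\sigma_ec_e$, where $c_e$ depends only on earlier signs. Here $|c_e|\le\kappa_j$ and $\sum_e|c_e|\le D_j$.

Put $\theta_j=1/(2s\kappa_j)$. For each of these row sums and each choice of $\pm$, maintain the positive number
$$\prod_{e\text{ already signed}}(1\pm\theta_j\sigma_ec_e).$$
Their total is initially at most $4N^2$. Its average over the two values of the next sign equals its current value. We choose each sign so that the total does not increase. Only the products with $c_e\ne0$ need updating.

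At the end, every product is at most $4N^2\le e^k$. Since $\ln(1+u)\ge u-u^2$ for $|u|\le1/2$,
$$\Big|\sum_e\sigma_ec_e\Big|\le\frac k{\theta_j}+\theta_j\kappa_jD_j=2s\kappa_jk+\frac{D_j}{2s}\le\frac{D_j}s .$$

*Conclusion.* The matrix $A_r$ is diagonal, so $\rho_r\le1/s$. By (A.1) and downward induction, $\rho_j\le4s^{-2^{j-r}}$. Since $L_\sigma=\mathrm{diag}(A_0\mathbf 1)-A_0$,
$$\|L_\sigma\|\le5s^{-2^{-r}}D\le5\varepsilon_r^2D .$$
The last step uses $r^22^r\le8^r/2$. Level $j$ has at most $2|E|s^j$ arcs, with labels of size at most $2^j$. This gives the running time. ∎

We use the following result of [CGL+20]. In deterministic time $m^{1+o(1)}$, the vertices of an unweighted graph can be partitioned into sets inducing subgraphs of conductance $m^{-o(1)}$, with at most half the edges joining different sets.

**Theorem A.2.** *Given a simple graph with $n\le N$ vertices, $m$ edges and integer weights at most $N^7$, we can deterministically find a reweighted subgraph with $nN^{O(1/r)}$ edges in time $mN^{O(1/r)}$. Its Laplacian $\tilde L$ satisfies $(1-\varepsilon_r)L\preceq\tilde L\preceq(1+\varepsilon_r)L$.*

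*Proof.* Expanding the weights in binary reduces the problem to $O(\log N)$ unweighted graphs. We describe one halving step for such a graph.

Apply the decomposition repeatedly to the edges left between parts. This partitions the edges into $O(\log N)$ families of vertex-disjoint graphs $F$, each of conductance at least $\phi=N^{-o(1)}$.

In each $F$, set aside the edges that meet a vertex of $F$-degree less than $D$. Split every other vertex $a$ into $\lceil d_F(a)/D\rceil\le2d_F(a)/D$ copies of degree at most $D$. Sign the remaining edges by Lemma A.1. Apply its bound to vectors that are constant on the copies of each vertex, and use $L_\sigma\mathbf 1=0$ and Cheeger's inequality:
$$|x^{\mathsf T}L_\sigma x|\le10\varepsilon_r^2\min_c\sum_ad_F(a)(x_a-c)^2\le20\varepsilon_r^2\phi^{-2}\,x^{\mathsf T}L_Fx .$$
Delete the edges of the more frequent sign, and double the weight of the other signed edges. This changes the Laplacian by $\pm L_\sigma$.

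The step sets aside $O(nD\log N)$ edges and at least halves the number of the others. Repeat it on the doubled edges. After $O(\log N)$ steps only edges that were set aside remain. The accumulated relative error is $N^{o(1)}\varepsilon_r^2\le\varepsilon_r$. ∎

## A.4 Proof of Lemma 3.1

A *product graph* has edge weights $\alpha_a\alpha_b$ for a nonnegative vector $\alpha$. A *bipartite product graph* has weights $\alpha_a\alpha'_b$ between its two sides. We use the following result of [KLP+16]; see also [KMP22, Section 5.1]. For either kind of graph on $z$ vertices, a $(1\pm\varepsilon)$-spectral approximation with $O(z\varepsilon^{-4})$ edges can be built deterministically in time $O(z\varepsilon^{-4})$. In the second case it is bipartite with the same sides.

To *compress* a sum of such graphs, approximate each summand with $\varepsilon=\varepsilon_r$ and merge parallel edges. Then round the weights down to multiples of $N^{-6}$, and apply Theorem A.2 after scaling. Apart from the rounding, the Laplacian changes by a factor $1\pm O(\varepsilon_r)$. The rounding changes each degree by at most $N^{-5}$.

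**Part 1.** Let $F:L^2(\pi')\to L^2(\pi)$ and $F':L^2(\pi'')\to L^2(\pi')$. Then
$$\langle x,FF'y\rangle_\pi=\sum_c\sum_{a,b}(\pi_aF_{ac})\,F'_{cb}\,x_ay_b .$$
Separate the positive and negative entries of $F$ and $F'$. This writes the form as $x^{\mathsf T}(K^+-K^-)y$, where each $K^\pm$ is a sum of bipartite product graphs of total size $O(z)$. By tameness, $K^++K^-$ has degrees at most $\pi$ on the left and at most $\pi''$ on the right.

Compress $K^+$ and $K^-$. The Laplacian form of each changes by at most $O(\varepsilon_r)(\|x\|_\pi^2+\|y\|_{\pi''}^2)$ at $(x,y)$. It follows that each degree changes by at most $O(\varepsilon_r)$ times the mass of its vertex. By polarization, the bilinear form between the two sides changes by $O(\varepsilon_r)$ in operator norm. Scaling by $1-O(\varepsilon_r)$ restores tameness.

**Part 2.** We use repeated squaring with sparsification, as in [RV05, PS14, CCL+15]. Let $W_0=W$. Given a self-adjoint stochastic $W_j$, the graph with weights
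$$\mu_a(W_j^2)_{ab}=\sum_c\mu_cW_j(c,a)W_j(c,b)$$
is a sum of product graphs. Compress it, and scale it by $1-O(\varepsilon_r)$ so that the degrees are at most $\mu$. Add loops to obtain a self-adjoint stochastic $W_{j+1}$.

We show by induction that $I-W_j$ is within a factor $1\pm\xi_j$ of $I-Y$, where $Y=W^{2^j}$ and $\xi_j=O(j\varepsilon_r)$. Since $Y\succeq0$, the hypothesis implies that $I+W_j$ is also within $1\pm\xi_j$ of $I+Y$. Every self-adjoint $A$ satisfies
$$2\langle x,(I-A^2)x\rangle=\min_y\big[\langle x+y,(I-A)(x+y)\rangle+\langle x-y,(I+A)(x-y)\rangle\big].$$
Hence $I-W_j^2$ is within $1\pm\xi_j$ of $I-Y^2$.

Compression adds relative error $O(\varepsilon_r)$ and a rounding error of norm $O(N^{-4})$. The rounding error vanishes on functions that are constant on each component of $G$. On the orthogonal complement of those functions, $I-Y^2\succeq I-W\succeq N^{-2}I/2$. So this error is also a relative error $O(\varepsilon_r)$, which completes the induction.

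At $j=\log_2t$ we obtain $\|W_j-W^t\|=O(\varepsilon_r\log N)$. ∎
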